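\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}
\def\p{{\mathbb P}}\def\e{{\mathbb E}}\def\q{{\mathbb Q}}
\def\C{{\mathcal C}}\def\D{{\mathcal D}}\def\K{{\mathcal K}}
\def\M{{\mathcal M}}\def\N{{\mathcal N}}\def\T{{\mathcal T}}
\def\U{{\mathcal U}}\def\en{{\mathsf e}}\def\one{{\bf 1}}
\def\osc{\operatorname{osc}}
\def\pf{\noindent{\it Proof}. }
\begin{document}

\centerline{\large\bf Diffusion in a Dirichlet environment}

\bigskip\bigskip

{\leftskip=2truecm \rightskip=2truecm \small
\noindent{\slshape\bfseries Summary.} A walk on $\Z^d$ which draws its steps from a P\'olya urn at each site becomes, once the limiting proportions of the urns are fixed, a Markov chain in an i.i.d.\ Dirichlet environment. For every $d\ge3$, we determine the parameters for which this chain is diffusive, and we prove a quenched invariance principle for all of them. This includes the symmetric case, where the walk is neither reversible, balanced nor ballistic. No smallness of the disorder is assumed. For the remaining parameters, the invariance principle holds after removal of the time spent in local traps. The proof rests on a general criterion: in dimension at least three, an i.i.d.\ environment is diffusive as soon as it has a stationary measure with enough moments.
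\par}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

The proportion of red balls in a P\'olya urn converges to a beta variable, and given this limit the draws are independent. The same beta--gamma structure underlies the description of a one-dimensional path given its occupation field, a problem which goes back to Aldous \cite{aldous} and to Warren and Yor \cite{wy}. A\"id\'ekon, Hu and Shi \cite{ahs} showed that dividing the local time flow of a perturbed reflecting Brownian motion by its occupation field yields a flow of Jacobi processes, independent of that field. The conditioned path is self-repelling and is governed by a Bass--Burdzy flow. Its self-attracting companion is the linearly reinforced motion of Lupu, Sabot and Tarr\`es \cite{lst}, which disintegrates into diffusions in a random potential. Local time flows have since given the scaling limits of other self-interacting walks \cite{kmmp,yu}. All these works are confined to the line.

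We ask what such a disintegration gives in higher dimension, for the walk which is built from the urns themselves. The question is suggested by \cite{ahs}, but the proofs do not use its results.

Let $\U$ be the set of the $2d$ unit vectors of $\Z^d$, and let $(\alpha_e)_{e\in\U}$ be positive weights. From a site $x$, the walk $(X_n)$ takes the step $e$ with probability proportional to $\alpha_e$ plus the number of times it has already taken this step from $x$. The limiting proportions $(\omega(x,x+e))_{e\in\U}$ of the urns are independent Dirichlet vectors with parameters $(\alpha_e)$. Given $\omega$, the walk is the Markov chain with transition probabilities $\omega$; see \cite{es}. We write $\p$ for the law of $\omega$ and $P_x^\omega$ for the {\it quenched} law of the chain started at $x$. The {\it annealed} law $\e[P_0^\omega(\cdot)]$ is that of the reinforced walk. The weights are {\it symmetric} if $\alpha_e=\alpha_{-e}$ for all $e$. Set
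$$
\kappa:=2\sum_{e\in\U}\alpha_e-\max_{e\in\U}(\alpha_e+\alpha_{-e}).
$$
This is the tail exponent of the time spent going back and forth along an edge.

We say that a process $(Y_n)$ satisfies the {\it quenched invariance principle} if there are a deterministic vector $v$ and a deterministic positive definite matrix $\Sigma$ such that, for $\p$-almost every $\omega$, the law under $P_0^\omega$ of
$$
\big(n^{-1/2}(Y_{\lfloor nt\rfloor}-ntv),\ t\ge0\big)
$$
converges, for the locally uniform topology, to that of a Brownian motion with covariance $\Sigma$. The annealed invariance principle, defined in the same way, is a consequence.

\bigskip
{\noindent\bf Theorem I.} {\it Let $d\ge3$. The walk $(X_n)$ satisfies the quenched invariance principle if $\kappa>2$, and also if $\kappa>1$ and the weights are symmetric. For all other weights, even the annealed invariance principle fails.}
\bigskip

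For instance, when all weights are equal to $\alpha$, the walk is diffusive if and only if $\alpha>1/(4d-2)$. The case $\alpha=1$, where the transition vectors are uniform on the simplex, is included. The next result shows that local traps are the only obstruction.

\bigskip
{\noindent\bf Theorem II.} {\it Let $d\ge3$ and let the weights be arbitrary. There is a stationary random set $\C(\omega)\subset\Z^d$, whose complement has finite components with exponential tails, such that the sequence of positions of the walk in $\C$ satisfies the quenched invariance principle. If the weights are symmetric, its velocity is zero. If moreover $\kappa\le1$, then
$$
\frac{\log\max_{t\le n}|X_t|}{\log n}\longrightarrow\frac\kappa2\qquad\hbox{in annealed probability.}
$$}

The Dirichlet law enters the proof of diffusivity only through moment bounds. We therefore obtain a criterion for general environments. Stationary measures are defined in Section \ref{s:pi}.

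\bigskip
{\noindent\bf Theorem III.} {\it For $d\ge3$, there is $p=p(d)$ with the following property. If a uniformly elliptic i.i.d.\ nearest-neighbour environment on $\Z^d$ has a stationary measure $\pi$ such that $\e[\pi(0)^p+\pi(0)^{-p}]<\infty$, then the walk satisfies the quenched invariance principle.}
\bigskip

Let us compare with earlier work. For Dirichlet environments in dimension $d\ge3$, Sabot proved transience \cite{s11}, then constructed the invariant law of the environment seen from the walk and characterized ballisticity \cite{s13}. Bouchet \cite{b} extended the construction to $\kappa\le1$ by accelerating the walk; see \cite{st} for a survey. Central limit theorems were obtained for ballistic walks under an additional ballisticity condition \cite{brs,bss}. To our knowledge, none was known for symmetric weights. For other i.i.d.\ environments with zero velocity, diffusivity has been established for balanced environments \cite{lawler}, for small isotropic perturbations of the simple random walk \cite{bk} or of Brownian motion \cite{sz}, and when sufficiently many coordinates perform a simple random walk \cite{bsz}. The theorem of Kozma and T\'oth \cite{kt} on divergence-free drifts requires an $H_{-1}$ bound, which is not available beforehand in our setting.

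The proof combines two inequalities. Let $u_\lambda$ be the quenched mean of the centred displacement at a geometric time of mean $1/\lambda$, and let $\D$ be the Dirichlet form of the environment seen from the walk. We show that, for some $\delta>0$,
$$
\|u_\lambda\|^2\le C\lambda^{-1+2\delta}\big(1+\D(u_\lambda)\big),
\qquad
\D(u_{\lambda/2})^{1/2}\le\D(u_\lambda)^{1/2}+\lambda^{1/2}\|u_\lambda\|.
$$
Thus $1+\D(u_\lambda)^{1/2}$ is multiplied by at most $1+C\lambda^\delta$ when $\lambda$ is halved. The product of these factors converges whatever the value of $C$, and this is why no small parameter is needed.

The first inequality is obtained by resampling one site at a time. This idea comes from the work of Rassoul-Agha and Sepp\"al\"ainen \cite{rs09} and of Berger and Zeitouni \cite{bz} on ballistic walks, where regeneration times control the effect of a site. It is also at the root of quantitative homogenization \cite{go}. The second inequality is that of Maxwell and Woodroofe \cite{mw}. Our construction of the stationary measure is a variant of Sabot's, and our treatment of traps is inspired by Bouchet's. The new step is to control the effect of a site by the Dirichlet form itself, the gain $\lambda^{2\delta}$ being extracted from the stationary measure.

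We do not treat dimension two, nor do we identify the limit processes in the non-diffusive regimes. Theorem III says nothing about the existence of a stationary measure for a general environment.

The paper is organized as follows. Section \ref{s:pi} constructs the stationary measure. Traps are removed in Section \ref{s:traps}. Section \ref{s:green} contains the estimates on the Green function, and Section \ref{s:mean} the two inequalities above. The three theorems are proved in Section \ref{s:ip}.

\section{The stationary measure}\label{s:pi}

Throughout, $d\ge3$, and the vectors $(\omega(x,x+e))_{e\in\U}$, $x\in\Z^d$, are i.i.d.\ with positive entries. We write $\tau_x$ for the shift of the environment, $Q_L:=[-L,L]^d\cap\Z^d$, and $G(x,y)$ for the expected number of visits to $y$ under $P_x^\omega$. A function $F$ of the environment is identified with the stationary field $F(x):=F(\tau_x\omega)$. A {\it stationary measure} is such a field $\pi$, with values in $(0,\infty)$, which satisfies almost surely
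$$
\sum_x\pi(x)\omega(x,y)=\pi(y),\qquad y\in\Z^d.
$$
We do not require it to be integrable. Let
$$
\underline\omega_L:=\min\{\omega(x,x+e):\ x\in Q_L,\ e\in\U\}.
$$

\begin{definition}
Let $p\ge1$. The environment satisfies $(H_p)$ if there are a stationary measure $\pi$ and an integer $L\ge1$ such that
$$
\e\big[(\pi(0)^p+\pi(0)^{-p})\one_{\{\underline\omega_L\ge\varepsilon\}}\big]<\infty\qquad\hbox{for all }\varepsilon>0.
$$
\end{definition}

We use three published facts on Dirichlet environments.

\begin{theorem}[Sabot \cite{s11,s13}]\label{t:sabot}
(i) Let $\omega$ be the Dirichlet environment with weights $(\alpha_e)$ on a discrete torus, and let $\pi$ be its invariant measure. Then $\check\omega(y,x):=\pi(x)\omega(x,y)/\pi(y)$ is a Dirichlet environment with weights $(\alpha_{-e})$.

(ii) On $\Z^d$ with $d\ge3$, $\e[G(0,0)^s]<\infty$ for $0<s<\kappa$.

(iii) If $d\ge3$, $\kappa>1$ and the weights are not symmetric, then $X_n/n$ converges almost surely to a nonzero vector.
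\end{theorem}

\begin{proposition}\label{p:H}
Every Dirichlet environment satisfies $(H_p)$ for all $p\ge1$.
\end{proposition}

\pf Let $\pi_N$ be the invariant measure on the torus of side $N$, normalized by $\sum_x\log\pi_N(x)=0$. For the basis vectors $e_1,\dots,e_d$,
$$
\log\pi_N(x+e_i)-\log\pi_N(x)=\log\omega(x,x+e_i)-\log\check\omega(x+e_i,x).
$$
By Theorem \ref{t:sabot} (i), the two terms on the right have the same law, so we may centre both. In each of the environments $\omega$ and $\check\omega$, distinct sites are independent. Moreover, the logarithm of a beta variable has exponential moments near zero. By the Cauchy--Schwarz inequality, there are $c,C>0$, independent of $N$, such that
\begin{equation}\label{e:gauss}
\e\exp\Big(\sum_{x,i}\theta(x,i)\big(\log\pi_N(x+e_i)-\log\pi_N(x)\big)\Big)\le C
\end{equation}
for every real function $\theta$ with $\sum\theta^2\le c$.

Let $A_L$ be the average of $\log\pi_N$ over $Q_L$. By summation by parts, $A_L$ is equal to the sum in \eqref{e:gauss} when $\theta$ is the unit electric current from the uniform probability on $Q_L$ to the uniform probability on the torus. As $N\to\infty$, $\sum\theta^2$ converges to the energy in $\Z^d$ of the uniform probability on $Q_L$, which is $O(L^{2-d})$. We can therefore fix $L$ such that $\e[e^{pA_L}+e^{-pA_L}]\le2C$ for all large $N$. Since $\pi_N(y)\ge\pi_N(x)\omega(x,y)$, we have $|\log\pi_N(0)-A_L|\le dL\log(1/\underline\omega_L)$. Hence
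$$
\e\big[(\pi_N(0)^p+\pi_N(0)^{-p})\one_{\{\underline\omega_L\ge\varepsilon\}}\big]\le2C\varepsilon^{-pdL}.
$$

The periodic extensions of $(\omega,\log\pi_N)$ are thus tight. Let $(\omega,\log\widetilde\pi)$ be a subsequential limit in law. This pair is translation invariant, $\widetilde\pi$ is invariant for $\omega$, and the last bound passes to the limit. Take $\pi(x):=\e[\widetilde\pi(x)\,|\,\omega]$. It is finite and invariant, and Jensen's inequality gives $(H_p)$. $\Box$

\section{The walk outside its traps}\label{s:traps}

From now until the end of Section \ref{ss:induced}, we consider an arbitrary environment which satisfies $(H_p)$ with $p$ large. Constants $c,C$ may depend on its law and on the fixed parameters. They never depend on the variables $\lambda$ and $n$ used below.

\subsection{Holes}

Call a site $x$ {\it open} if $\underline\omega_L(x)\ge\varepsilon$, and {\it closed} otherwise. The open sites form a finitely dependent field whose density tends to $1$ as $\varepsilon\to0$. Two sites are $*$-adjacent if their $\ell^\infty$ distance is $1$. For a set $A$, let $\partial A$ be the set of sites outside $A$ which are $*$-adjacent to $A$. The word ``connected'' refers to nearest-neighbour paths.

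We fix $\varepsilon$ so small that the following standard facts hold.
\begin{enumerate}
\item[(a)] Almost surely there is a unique infinite open cluster $\C$. The $*$-connected components of its complement, called {\it holes}, are finite. The diameter of the hole containing a given site has an exponential tail.
\item[(b)] For every hole $H$, the set $\partial H$ is connected and contained in $\C$.
\end{enumerate}
The first is given by the Peierls argument. The second is the connectivity of the exterior $*$-boundary of a finite $*$-connected set \cite{timar}. Both remain true if all sites of a fixed cube are declared closed.

Declare the sites of $x+Q_L$ closed. Let $\C^x$ be the resulting infinite cluster, and let $B_x$ be the resulting hole which contains $x$.

\begin{lemma}\label{l:B}
The sets $B_x$ and $\C\setminus B_x$ do not depend on $\omega(x,\cdot)$. The set $\partial B_x$ is connected and contained in $\C$. Every hole which meets $x+Q_1$ is contained in $B_x$.
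\end{lemma}

\pf The state of a site outside $x+Q_L$ does not depend on $\omega(x,\cdot)$, so neither do $\C^x$ and $B_x$. The last two assertions follow from $\C^x\subset\C$ and (b). If $y\in\C\setminus\C^x$, an open path leads from $y$ to $x+Q_L$. Up to its first visit to this cube the path avoids $\C^x$, so that $y\in B_x$. Hence $\C\setminus B_x=\C^x$. $\Box$

\bigskip

Let $\rho(x):=2\sqrt d+\operatorname{diam}B_x$, which has an exponential tail. By H\"older's inequality, for any nonnegative stationary field $Y$ and $0<r<r'$,
\begin{equation}\label{e:sum}
\e\Big[\Big(\sum_{|y|\le\rho(0)}Y(y)\Big)^r\Big]\le C\,\e\big[Y(0)^{r'}\big]^{r/r'}.
\end{equation}
We call a nonnegative random variable {\it tame} if it has a finite moment of order $p/c_d$, where $c_d$ depends only on $d$. The letter $\K$ stands for a tame variable, which may change from line to line and never depends on $\lambda$. Only boundedly many such variables will occur. By taking $p$ large, we therefore give all of them as many moments as we wish.

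By \eqref{e:sum} and $(H_p)$, the variable
$$
\M(x):=\rho(x)+\sum_{y\in\C,\ |y-x|\le\rho(x)}\big(\pi(y)+\pi(y)^{-1}\big)
$$
is tame. Let $\eta\in(0,1)$ be a small constant, depending only on $d$, to be chosen in Section \ref{s:green}. Bounding a supremum by a sum, we see that for large $p$,
$$
K:=\sup_x\,(1+|x|)^{-\eta}\M(x)\quad\hbox{is tame.}
$$

Let $\phi(x):=x$ for $x\in\C$. For $x$ in a hole $H$, let $\phi(x)$ be the first point of $\partial H$ in lexicographic order. The local energy of a function $f$ on $\Z^d$ is
$$
\en_f(y):=\pi(y)\sum_{e\in\U}\one_{\{y,\,y+e\in\C\}}\,|f(y+e)-f(y)|^2.
$$
We write $\osc_Af$ for the diameter of $f(A)$.

\begin{lemma}
For every site $x$ and every neighbour $x'$ of $x$,
\begin{equation}\label{e:ext}
|f(\phi(x'))-f(\phi(x))|^2+(\osc_{\partial B_x}f)^2\le C\M(x)^{d+1}\sum_{|y-x|\le\rho(x)}\en_f(y).
\end{equation}
\end{lemma}

\pf Either $x$ and $x'$ are both in $\C$, or $\phi(x)$ and $\phi(x')$ lie on the boundary of one hole, which is contained in $B_x$. In both cases, $\phi(x)$ and $\phi(x')$ are joined by a simple path of $\C$ within distance $\rho(x)$ of $x$. The same is true of any two points of $\partial B_x$. Such a path has at most $C\rho(x)^d$ edges, and $\pi\ge1/\M(x)$ along it. Apply the Cauchy--Schwarz inequality. $\Box$

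\subsection{The induced chain}

Let $\sigma_0<\sigma_1<\cdots$ be the successive times which the walk spends in $\C$, and let $\widehat P$ be the transition kernel of $(X_{\sigma_k})$. Since holes are finite, the restriction of $\pi$ to $\C$ is invariant for $\widehat P$. Translation invariance then shows that the probability measure
$$
\q(d\omega):=\frac{\pi(0)\one_{\{0\in\C\}}}{\e[\pi(0)\one_{\{0\in\C\}}]}\,\p(d\omega)
$$
is invariant for the Markov chain $\omega_k:=\tau_{X_{\sigma_k}}\omega$. We denote the kernel of this chain by $\widehat P$ as well. We write $\widehat\e$ for the expectation under $\q(d\omega)P_0^\omega$, and $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(\q)$. The Dirichlet form is
$$
\D(F):=\langle F,(I-\widehat P)F\rangle=\tfrac12\,\widehat\e\,|F(\omega_1)-F(\omega_0)|^2.
$$
Each edge of $\C$ is crossed with probability at least $\varepsilon$, so that
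\begin{equation}\label{e:De}
\e[\en_F(0)]\le C\D(F).
\end{equation}
If $\widehat PF=F$, then $\D(F)=0$ and $F$ is constant along $\C$. By ergodicity of $\p$, it is almost surely constant. The chain $(\omega_k)$ is therefore ergodic.

The walk reaches $\C$ in finite time from any site, and $\q$ is equivalent to $\p(\cdot\,|\,0\in\C)$. Hence almost sure and quenched limit theorems under $\q$ also hold under $\p$.

\begin{lemma}\label{l:clock}
Under $\widehat\e$, the variable $\max_{t\le\sigma_1}|X_t|$ has all moments. If $\e[G(0,0)^s]<\infty$ and $0<r<s$, then $\widehat\e[\sigma_1^r]<\infty$, provided $p$ is large in terms of $d$, $r$ and $s$.
\end{lemma}

\pf The time $\sigma_1$ is at most the exit time from $B_0$, so $|X_t|\le\rho(0)$ for $t\le\sigma_1$. From any starting point, this exit time has mean at most $\sum_{z\in B_0}G(z,z)$. By the Markov property, its $r$-th moment is at most $C(\sum_{z\in B_0}G(z,z))^r$. We conclude with \eqref{e:sum} and H\"older's inequality, the density of $\q$ being tame. $\Box$

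\section{The Green function}\label{s:green}

We show that the stationary measure alone forces the Green function to decay polynomially. Let $\beta:=(2d+2)\eta$ and $w(x):=(1+|x|)^{-\beta}$. We choose $\eta$ so that $\beta+\eta\le1/12$, and small enough for the following proof.

\begin{lemma}\label{l:sob}
For every finitely supported $f:\Z^d\to\R$,
$$
\Big(\sum_{x\in\C}\big(w(x)f(x)^2\big)^{\frac d{d-2}}\Big)^{\frac{d-2}d}\le\K\sum_{x,y}\pi(x)\omega(x,y)\big(f(x)-f(y)\big)^2.
$$
\end{lemma}

\pf Let $F:=w^{1/2}\,(f\circ\phi)$, which is finitely supported. For neighbours $x,x'$,
$$
|F(x')-F(x)|\le C_d\,w(x)^{1/2}|f(\phi(x'))-f(\phi(x))|+C_d\,\beta\,\frac{|F(x)|}{1+|x|},
$$
where $C_d$ depends only on $d$. Square and sum over the edges. By Hardy's inequality on $\Z^d$, the contribution of the last term is absorbed by the left-hand side when $\beta$ is small. By the Sobolev inequality on $\Z^d$ and \eqref{e:ext}, the left-hand side in the lemma is then at most
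$$
C\sum_y\en_f(y)\sum_xw(x)\M(x)^{d+1}\one_{\{|y-x|\le\rho(x)\}}.
$$
The indicator is at most $(2\M(x)/(1+|y-x|))^{d+1}$, and $w\M^{2d+2}\le K^{2d+2}$. The inner sum is thus at most $CK^{2d+2}$. Finally, $\omega\ge\varepsilon$ on the edges of $\C$. $\Box$

\begin{proposition}\label{p:green}
On the event $\{0\in\C\}$, we have $G(z,0)\le\K(1+|z|)^{-1/4}$ for all $z\in\Z^d$.
\end{proposition}

\pf Let $h(x)$ be the expected number of visits to $0$ by the walk started at $x$ and killed on leaving a large box containing $0$ and $z$. It suffices to bound $t:=h(z)>0$ uniformly in the box. Put $\Phi(r):=r\wedge t$ and $\Psi(r):=\int_0^r\Phi$.

Inside the box, $h(x)-\sum_y\omega(x,y)h(y)=\one_{\{x=0\}}$. We multiply by $\pi(x)\Phi(h(x))$ and sum over $x$. We then add the identity
$$
\sum_{x,y}\pi(x)\omega(x,y)\big(\Psi(h(y))-\Psi(h(x))\big)=0,
$$
which expresses the invariance of $\pi$. This gives
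$$
\sum_{x,y}\pi(x)\omega(x,y)\int_{h(x)}^{h(y)}\big(\Phi(r)-\Phi(h(x))\big)\,dr=\pi(0)\Phi(h(0))\le\pi(0)t.
$$
Since $\Phi$ is nondecreasing and $1$-Lipschitz, the integral is at least $\frac12(\Phi(h(y))-\Phi(h(x)))^2$. For $f:=\Phi\circ h$, the right-hand side of Lemma \ref{l:sob} is therefore at most $\K t$.

By the maximum principle, $0$ and $z$ are joined by a path along which $h\ge t$. Follow it from $0$ until it first reaches distance $|z|$. The holes which it meets have diameter at most $CK(1+|z|)^\eta$. Hence it contains at least $\max\{1,c(1+|z|)^{1-\eta}/K\}$ points of $\C$, and $f=t$ at these points. Since $(d-2)/d\ge1/3$, Lemma \ref{l:sob} yields
$$
t^2(1+|z|)^{-\beta+(1-\eta)/3}\le\K t.
$$
The exponent is at least $1/4$. $\Box$

\bigskip

For $\lambda\in(0,1]$, we stop the walk at each visit to $\C$ with probability $\bar\lambda:=\lambda/(1+\lambda)$, independently. The stopping occurs at time $T=\sigma_\N$, where $\N$ is geometric with mean $1/\lambda$. Let $G_\lambda(z,y)$ be the expected number of visits to $y$ during $[0,T]$, starting from $z$.

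\begin{corollary}\label{c:l2}
Let $\delta_0:=1/(5d+5)$. On $\{0\in\C\}$, for all $\lambda\in(0,1]$,
$$
\sum_{z\in\Z^d}G_\lambda(z,0)^2\le\K\lambda^{-1+\delta_0}.
$$
\end{corollary}

\pf In a hole $H$, the function $G_\lambda(\cdot,0)$ is bounded by its maximum on $\partial H$. By Lemma \ref{l:B}, the sum is therefore at most $\sum_{z\in\C}|B_z|\,G_\lambda(z,0)^2$. The invariance of $\pi$ for $\widehat P$ gives
$$
\sum_{z\in\C}\pi(z)G_\lambda(z,0)=\pi(0)\sum_{k\ge0}(1+\lambda)^{-k}\le2\pi(0)/\lambda.
$$
Let $\ell\ge1$, and recall that $(d+1)\eta\le1/24$. By Proposition \ref{p:green}, the sites with $|z|\le\ell$ contribute at most $\K\ell^d$. For $z\in\C$ with $|z|>\ell$,
$$
\frac{|B_z|\,G_\lambda(z,0)}{\pi(z)}\le C\M(z)^{d+1}G(z,0)\le\K\ell^{-1/5},
$$
so these sites contribute at most $\K\ell^{-1/5}/\lambda$. Take $\ell=\lambda^{-1/(d+1)}$. $\Box$

\section{The mean displacement}\label{s:mean}

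Fix $s>2$ and $a\in\R^d$. We assume that
\begin{equation}\label{e:as}
a=0\qquad\hbox{or}\qquad\e[G(0,0)^s]<\infty,
\end{equation}
and that $p$ is large in terms of $d$ and $s$. Let $b:=\widehat\e[X_{\sigma_1}-a\sigma_1]$, and set
$$
Z_k:=X_{\sigma_k}-a\sigma_k-bk,\qquad\xi_k:=Z_k-Z_{k-1},\qquad g(\omega):=E_0^\omega[\xi_1].
$$
Under $\widehat\e$, the sequence $(\xi_k)$ is stationary and centred. For $y\in\Z^d$, define
$$
U_\lambda(y):=E_y^\omega[Z_\N],\qquad u_\lambda(y):=U_\lambda(y)-y.
$$
The field $u_\lambda$ is stationary. By the Markov property, $\q$-almost surely,
\begin{equation}\label{e:res}
\lambda u_\lambda+(I-\widehat P)u_\lambda=g.
\end{equation}
In particular, $u_\lambda$ has mean zero under $\q$.

We first record crude bounds. Fix $r\in[1,s)$ and take $p$ large enough. By Lemma \ref{l:clock}, $\widehat\e|\xi_1|^r<\infty$, so \eqref{e:res} shows that the norm of $u_\lambda$ in $L^r(\q)$ is at most $C/\lambda$. Put
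$$
\Theta:=|a|\sum_{z\in B_0}G(z,z),
$$
which belongs to $L^r(\p)$. If $0$ lies in a hole $H$, then $|u_\lambda(0)|\le\max_{\partial H}|u_\lambda|+\rho(0)+\Theta$. Recall that $\pi(0)^{-1}\one_{\{0\in\C\}}$ is tame. Applying these bounds with a slightly larger $r$, together with H\"older's inequality and \eqref{e:sum}, we get
\begin{equation}\label{e:crude}
\Big\|\,|u_\lambda(0)|+\sum_{y\in\partial B_0}|u_\lambda(y)|\,\Big\|_{L^r(\p)}\le C/\lambda.
\end{equation}
We will use this for boundedly many values of $r$, all fixed in terms of $s$. Let $q:=1+s/2\in(2,s)$.

\subsection{Resampling a site}

Let $\omega'$ be obtained from $\omega$ by resampling $\omega(0,\cdot)$ independently. Primes refer to $\omega'$. We write $B:=B_0$, which is the same set for both environments, and we drop the index $\lambda$ from $u_\lambda$ and $U_\lambda$.

\begin{lemma}\label{l:resample}
There is a variable $R\ge0$, whose $L^q$ norm is bounded uniformly in $\lambda$, such that for all $z\in\Z^d$,
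$$
|u'(z)-u(z)|\le\big(2\osc_{\partial B}u+R\big)\Big(\one_B(z)+\sum_{y\in\partial B}G'_\lambda(z,y)\Big).
$$
\end{lemma}

\pf Define
$$
\T f(y):=\bar\lambda\one_\C(y)\,y+\big(1-\bar\lambda\one_\C(y)\big)\Big(\sum_z\omega(y,z)f(z)-a-b\one_\C(y)\Big).
$$
Then $\T U=U$ and $\T'U'=U'$. By Lemma \ref{l:B}, $\T f(y)=\T'f(y)$ for $y\notin B$. Let $\widetilde U$ be equal to $U$ outside $B$ and solve $\T'\widetilde U=\widetilde U$ in $B$. Put $\Delta:=\max_B|\widetilde U-U|$.

The function $\psi:=\T'\widetilde U-\widetilde U$ vanishes in $B$. Outside $B$, it is equal to $\T\widetilde U-\T U$. Hence it is supported by $\partial B$ and bounded by $\Delta$. Subtracting the equations for $U'$ and $\widetilde U$, and iterating, we obtain
$$
U'(z)-\widetilde U(z)=\sum_{y\in\partial B}G'_\lambda(z,y)\psi(y).
$$
The remainder in this iteration tends to zero, for the following reason. Almost surely, $u$ and $u'$ grow at most polynomially, by \eqref{e:crude}. So does $|X_{\sigma_k}|$ as a function of $k$, since a step of the induced chain from $x$ has length at most $\rho(x)\le K'(1+|x|)^\eta$. On the other hand, $\N$ is geometric.

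It remains to bound $\Delta$. Start the walk at $y\in B$ and run it until it is stopped or leaves $B$. Give it the payoff $U(x)$ if it leaves $B$ at $x$, and the payoff $x$ if it is stopped at $x\in B$. Subtract $a$ for each step, and $b$ for each visit to the infinite cluster in $B$ which it survives. The mean result is $U(y)$ in the environment $\omega$, and $\widetilde U(y)$ in the environment $\omega'$.

Fix $y_0\in\partial B$. The payoff is within $\osc_{\partial B}u+2\rho(0)$ of $U(y_0)$ if the walk leaves $B$, and within $|u(y_0)|+2\rho(0)$ if it is stopped. The mean number of visits to the infinite cluster in $B$ is at most $\sum_{z\in B\cap\C}G(z,z)$, or its analogue for $\omega'$. This is tame by Proposition \ref{p:green}. In particular, the walk is stopped with probability at most $\lambda\K$. The steps contribute at most $\Theta$, respectively $\Theta'$. Therefore $\Delta\le2\osc_{\partial B}u+R$, with
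$$
R:=\K\Big(1+\lambda\sum_{y\in\partial B}|u(y)|\Big)+\Theta+\Theta'.
$$
By \eqref{e:crude} and H\"older's inequality, $R$ is bounded in $L^q$. $\Box$

\begin{proposition}\label{p:var}
Let $\delta:=\delta_0/4$. For all $\lambda\in(0,1]$,
$$
\|u_\lambda\|^2\le C\lambda^{-1+2\delta}\big(1+\D(u_\lambda)\big).
$$
\end{proposition}

\pf Let $\gamma:=\delta_0/(4d+6)$. If $\|Y\|_{L^q}\le C/\lambda$, then for $p$ large the inequalities of H\"older and Markov give
\begin{equation}\label{e:trunc}
\e\big[\K\,Y^2\,\one_{\{\K>\lambda^{-\gamma}\}}\big]\le C.
\end{equation}

By the Efron--Stein inequality \cite{efron}, the variance of $u(0)$ under $\p$ is at most the sum, over all sites $x$, of the mean square change of $u(0)$ when the site $x$ is resampled. Translating each term by $-x$, we get
$$
\e\big|u(0)-\e u(0)\big|^2\le\e\sum_z|u'(z)-u(z)|^2.
$$
We use Lemma \ref{l:resample}, and apply Corollary \ref{c:l2} in the environment $\omega'$ at each point of $\partial B$. This yields
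$$
\e\big|u(0)-\e u(0)\big|^2\le\lambda^{-1+\delta_0}\,\e\big[\K\big((\osc_{\partial B}u)^2+R^2\big)\big],
$$
where we may assume that $\K\ge\M(0)$.

The term $\e[\K R^2]$ is bounded, since $q>2$. By \eqref{e:crude} and \eqref{e:trunc}, so is the contribution of the oscillation on $\{\K>\lambda^{-\gamma}\}$. On the complementary event, \eqref{e:ext} gives
$$
\K(\osc_{\partial B}u)^2\le C\lambda^{-(d+2)\gamma}\sum_{|y|\le\lambda^{-\gamma}}\en_u(y).
$$
By \eqref{e:De}, the right-hand side has mean at most $C\lambda^{-(2d+2)\gamma}\D(u)$. Thus
$$
\e\big|u(0)-\e u(0)\big|^2\le C\lambda^{-1+\delta_0-(2d+2)\gamma}\big(1+\D(u)\big).
$$

Finally, $u$ is centred under $\q$, so $\|u\|\le\|u-\e u(0)\|$. Applying \eqref{e:trunc} to the density of $\q$, we obtain
$$
\|u\|^2\le\lambda^{-\gamma}\,\e\big|u(0)-\e u(0)\big|^2+C.
$$
Since $\delta_0-(2d+3)\gamma=2\delta$, the proposition follows. $\Box$

\subsection{Induction on scales}

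\begin{theorem}\label{t:mean}
For $\lambda\in\{1,\frac12,\frac14,\dots\}$,
\begin{equation}\label{e:main}
\|u_\lambda\|\le C\lambda^{-1/2+\delta},\qquad\D(u_{\lambda/2}-u_\lambda)\le C\lambda^{2\delta}.
\end{equation}
Consequently, $\|E_0^\omega[Z_n]\|\le Cn^{1/2-\delta}$ for all $n\ge1$.
\end{theorem}

\pf By \eqref{e:res}, the difference $F:=u_{\lambda/2}-u_\lambda$ solves $\frac\lambda2F+(I-\widehat P)F=\frac\lambda2u_\lambda$. Taking the scalar product with $F$, we get
\begin{equation}\label{e:mw}
\D(F)=\tfrac\lambda2\big(\langle u_\lambda,F\rangle-\|F\|^2\big)\le\lambda\|u_\lambda\|^2.
\end{equation}
Let $D(\lambda):=1+\D(u_\lambda)^{1/2}$. Since $\D^{1/2}$ is a seminorm, \eqref{e:mw} and Proposition \ref{p:var} give
$$
D(\lambda/2)\le D(\lambda)+\lambda^{1/2}\|u_\lambda\|\le(1+C\lambda^\delta)D(\lambda).
$$
As $D(1)<\infty$, the function $D$ is bounded along dyadic values of $\lambda$. Proposition \ref{p:var} and \eqref{e:mw} now yield \eqref{e:main}. For the last assertion, \eqref{e:res} shows that
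$$
E_0^\omega[Z_n]=\sum_{k<n}\widehat P^kg=u_\lambda-\widehat P^nu_\lambda+\lambda\sum_{k<n}\widehat P^ku_\lambda.
$$
Take $\lambda$ dyadic and of order $1/n$. $\Box$

\section{The invariance principle}\label{s:ip}

\subsection{The induced chain and proof of Theorem III}\label{ss:induced}

We use the following result on additive functionals; see \cite{mw,dl,rs08}, and \cite{cm} for a stronger statement.

\begin{theorem}\label{t:additive}
Let $(\zeta_k)$ be a stationary ergodic Markov chain on a Polish space. Let $F$ be a centred $\R^d$-valued function such that $F(\zeta_0)$ has a moment of order larger than $2$, and put $S_n:=F(\zeta_1)+\dots+F(\zeta_n)$. Suppose that the $L^2$ norm of $E[S_n\,|\,\zeta_0]$ is $O(n^{1/2-\delta})$ for some $\delta>0$. Then, for almost every starting point, $n^{-1/2}S_{\lfloor n\cdot\rfloor}$ converges in law to a Brownian motion with covariance $\lim n^{-1}E[S_nS_n^\top]$.
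\end{theorem}

\begin{theorem}\label{t:Z}
Assume \eqref{e:as}, and $(H_p)$ with $p$ large in terms of $d$ and $s$. Then $(Z_k)$ satisfies the quenched invariance principle, with velocity zero.
\end{theorem}

\pf Apply Theorem \ref{t:additive} to the chain $\zeta_k:=(\omega_k,\xi_k)$. Its transitions depend only on the first coordinate, so it is ergodic. The hypotheses hold by Lemma \ref{l:clock} and Theorem \ref{t:mean}. It remains to show that the covariance $\Sigma$ is positive definite.

By \eqref{e:res}, the variables
$$
m_k^\lambda:=\xi_k+u_\lambda(\omega_k)-(1+\lambda)u_\lambda(\omega_{k-1})
$$
are stationary martingale differences. By \eqref{e:main}, they converge in $L^2$ along dyadic $\lambda$ to limits $m_k$, with an error $O(\lambda^\delta)$. Taking $\lambda$ of order $1/n$, we see that $Z_n-\sum_{k\le n}m_k$ has $L^2$ norm $O(n^{1/2-\delta})$. Hence $\Sigma=\widehat\e[m_1m_1^\top]$.

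Fix $\vartheta\in\R^d$, and let $f_\lambda:=\vartheta\cdot U_\lambda$ and $r:=\vartheta\cdot(a+b)$. Keeping only the steps along edges of $\C$, and using $\lambda\|u_\lambda\|\to0$, we get
$$
\vartheta^\top\Sigma\vartheta\ge c\limsup_{\lambda\to0}\ \e\sum_{e\in\U}\one_{\{0,\,e\in\C\}}\big(\pi(0)\wedge\pi(e)\big)\big(f_\lambda(e)-f_\lambda(0)-r\big)^2.
$$
By translation invariance, we may reverse the edge, which changes $r$ into $-r$. We have $(t-r)^2+(t+r)^2\ge2t^2$, and $\pi(e)\ge\varepsilon\pi(0)$ when $0\in\C$. Therefore
$$
\vartheta^\top\Sigma\vartheta\ge c\limsup_{\lambda\to0}\ \e[\en_{f_\lambda}(0)].
$$
On the other hand, the field $f_\lambda(\phi(x))-\vartheta\cdot x$ is stationary and integrable. By \eqref{e:ext} and the Cauchy--Schwarz inequality, for each $e\in\U$,
\begin{align*}
|\vartheta\cdot e|&=\big|\e[f_\lambda(\phi(e))-f_\lambda(\phi(0))]\big|\\
&\le C\sum_y\e\big[\M(0)^{d+1}\one_{\{\rho(0)\ge|y|\}}\big]^{1/2}\,\e[\en_{f_\lambda}(0)]^{1/2}.
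\end{align*}
The series converges. Hence $\vartheta^\top\Sigma\vartheta\ge c|\vartheta|^2$. $\Box$

\bigskip
\noindent{\it Proof of Theorem III}. Condition $(H_p)$ holds with $L=1$. When $\varepsilon$ is smaller than the ellipticity constant, all sites are open and $\sigma_k=k$. Apply Theorem \ref{t:Z} with $a=0$ and $s=3$. $\Box$

\subsection{The clock and proofs of Theorems I and II}

We return to Dirichlet environments, for which $p$ can be taken arbitrarily large by Proposition \ref{p:H}. Let $e_*$ maximize $\alpha_e+\alpha_{-e}$, and tile $\Z^d$ by dominoes $\{x,x+e_*\}$. Let $\Lambda_j$ be the duration of the first stay of the walk in the $j$-th domino which it discovers.

\begin{lemma}\label{l:domino}
There is $c>0$ such that the following holds under the annealed law.

(i) The sequence $(\Lambda_j)$ stochastically dominates an i.i.d.\ sequence whose tail at $n$ is at least $cn^{-\kappa}$ for all $n\ge1$.

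(ii) Almost surely, for $k$ large, the first $\lfloor ck\rfloor$ of these stays are over by time $\sigma_k$.
\end{lemma}

\pf When the walk discovers a domino, the transition vectors at its two sites are independent of the past. The conditional probability of $n$ successive round trips in it is
$$
\e[\omega(0,e_*)^n]\ \e[\omega(0,-e_*)^n].
$$
By the formula for the moments of a beta variable, this is of order $n^{-\kappa}$, which proves (i). By Proposition \ref{p:green}, the walk has a positive probability of never returning to its starting point. By the ergodic theorem, a positive fraction of the times $\sigma_j$ are last visits to a site. The number of sites visited by time $\sigma_k$ thus grows linearly in $k$, and (ii) follows. $\Box$

\bigskip
\noindent{\it Proof of Theorem II}. The first assertion is Theorem \ref{t:Z} with $a=0$. The velocity $b$ is the almost sure limit of $X_{\sigma_k}/k$. For symmetric weights, the annealed law and the definition of $\C$ are invariant under $x\mapsto-x$, so $b=0$.

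By Lemma \ref{l:clock} and the Borel--Cantelli lemma, almost surely
\begin{equation}\label{e:gap}
\max_{j\le k}\ \max_{\sigma_j\le t\le\sigma_{j+1}}|X_t-X_{\sigma_j}|=o(\sqrt k).
\end{equation}
For symmetric weights, $k^{-1/2}\max_{t\le\sigma_k}|X_t|$ therefore converges in law to a positive variable. Suppose that $\kappa\le1$. Lemma \ref{l:domino} shows that $\sigma_k\ge k^{1/\kappa-o(1)}$ almost surely. Let $r<\kappa$. By Theorem \ref{t:sabot} (ii) and Lemma \ref{l:clock}, we can choose $p$ so that $\widehat\e[\sigma_1^r]<\infty$. Since $r<1$, the ergodic theorem gives
$$
\sigma_k^r\le\sigma_0^r+\sum_{j\le k}(\sigma_j-\sigma_{j-1})^r=O(k).
$$
Hence, with probability tending to one, $\log\max_{t\le n}|X_t|/\log n$ lies between $r/2-o(1)$ and $\kappa/2+o(1)$. This quantity does not depend on $p$, so we may let $r\uparrow\kappa$. $\Box$

\bigskip
\noindent{\it Proof of Theorem I}. Let $k(n):=\max\{k:\sigma_k\le n\}$.

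Suppose first that $\kappa>1$. By Theorem \ref{t:sabot} (ii) and Lemma \ref{l:clock}, we can choose $p$ so that $\mu:=\widehat\e[\sigma_1]<\infty$. By the ergodic theorem and \eqref{e:gap}, almost surely
$$
k(n)/n\to1/\mu,\qquad X_n/n\to v:=\widehat\e[X_{\sigma_1}]/\mu.
$$
If the weights are symmetric, then $v=0$. If $\kappa>2$, then $\e[G(0,0)^s]<\infty$ for some $s>2$. In both cases \eqref{e:as} holds with $a=v$, and then $b=0$. Theorem \ref{t:Z} therefore applies to $Z_k=X_{\sigma_k}-v\sigma_k$. Moreover, almost surely
$$
\max_{t\le n}\big|X_t-vt-Z_{k(t)}\big|=o(\sqrt n).
$$
This follows from \eqref{e:gap} and, when $v\ne0$, from $\widehat\e[\sigma_1^2]<\infty$. A linear change of time gives the quenched invariance principle for $(X_n)$, with covariance $\Sigma/\mu$.

Suppose next that $1<\kappa\le2$ and that the weights are not symmetric. By Theorem \ref{t:sabot} (iii), $v\ne0$, and $v$ is the only possible centring. By Lemma \ref{l:domino}, with probability bounded away from zero, the walk stays in one domino for $\sqrt n$ consecutive steps before time $2\mu n$. The process $n^{-1/2}(X_{\lfloor nt\rfloor}-ntv)$ then moves by $|v|+o(1)$ in a time $n^{-1/2}$. It cannot converge to a continuous process.

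Suppose finally that $\kappa\le1$. By Lemma \ref{l:domino} and the law of large numbers, $\sigma_k/k\to\infty$, so $k(n)=o(n)$. Theorem \ref{t:Z} with $a=0$, together with \eqref{e:gap}, gives $X_n=b\,k(n)+o(\sqrt n)$ in probability. The only possible centring is thus zero, and the components of $X_n/\sqrt n$ orthogonal to $b$ tend to zero. No limit with positive definite covariance is possible. $\Box$

\end{document}
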